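\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\cHyp}{\overline{\mathbb{H}^2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}

\title[Nielsen--Thurston classification in infinite type]{A Nielsen--Thurston classification for surfaces of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be any mapping class of an orientable hyperbolic surface of any topological type. We show that $f$ preserves a canonical geodesic lamination such that the first return map to each periodic complementary piece has finite order, is an irrational rotation of a disk, is pseudo-Anosov, or is isotopic to a homeomorphism with no periodic points. The main tool is a normal form for all mapping classes: some representative permutes a system of topological half planes, each uniformly close to a hyperbolic one. We also extend Buckminster's theorem on the persistence of periodic points from endperiodic maps to arbitrary mapping classes. For a large class of pseudo-Anosov mapping classes, we find a representative that preserves transverse singular foliations and minimizes the number of periodic points of every period.
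\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon L\to L$ be an orientation-preserving homeomorphism of a connected orientable surface with no boundary and nonabelian fundamental group. If $L$ has finite type, then $f$ decomposes canonically into finite order and pseudo-Anosov pieces, and pseudo-Anosov maps have the fewest periodic points in their isotopy classes \cite{Th}. Finding an analogue of this theorem in infinite type is a basic problem about big mapping class groups (see the introductions of \cite{LMT} and \cite{BFT}).

Answers are known for special families. For endperiodic maps, Handel and Miller constructed a pair of invariant laminations \cite{CCF}. In the atoroidal case Landry, Minsky, and Taylor constructed spun pseudo-Anosov representatives \cite{LMT}, and Buckminster proved that these minimize the number of periodic points of every sufficiently high period \cite{Bu}. At the other extreme, Bestvina, Fanoni, and Tao decomposed well-tempered mapping classes into periodic maps and translations, and announced a decomposition of all tempered ones \cite{BFT}. Limiting laminations for other explicit families are found in \cite{AP}. Our main theorem places no hypothesis on $f$ or on the ends of $L$.

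\begin{thmx}\label{thm:A}
Every mapping class $f$ of $L$ canonically determines three $f$-invariant geodesic laminations $\Lambda^+$, $\Lambda^-$, and $\rho$, possibly empty, such that no leaf of $\rho$ crosses $\Lambda^\pm$. If a component $X$ of $L\setminus\rho$ is preserved by a positive power of $f$, then the first return map $f_X$ is of one of the following types.
\begin{enumerate}
\item \emph{Finite order:} a positive power of $f_X$ is isotopic to the identity of $X$.
\item \emph{Irrational rotation:} $X$ is a disk whose ideal vertices form a Cantor set, on which $f_X$ acts minimally with irrational rotation number.
\item \emph{Pseudo-Anosov:} $\Lambda^+\cap X$ and $\Lambda^-\cap X$ are transverse laminations, periodic leaves are dense in each, and every complete geodesic meeting $X$ crosses one of them.
\item \emph{Brouwer:} $X$ is disjoint from $\Lambda^\pm$, and $f_X$ is isotopic to a homeomorphism of $X$ with no periodic points.
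\end{enumerate}
\end{thmx}

Call $f$ \emph{irreducible} if $\rho$ is empty. Thus an irreducible mapping class has finite order, is pseudo-Anosov, or contains a homeomorphism with no periodic points.

Bestvina, Fanoni, and Tao proposed that a general structure theorem should separate pieces carrying two transverse laminations from tempered pieces. Theorem \ref{thm:A} makes a canonical separation of this kind, with the remaining pieces described by their periodic points instead of by temperedness. We do not subdivide the Brouwer pieces, so their results complement ours.

The homeomorphisms in the Brouwer case come from a normal form that exists in every mapping class. A lift $h$ of a power of $f$ acts on the circle at infinity, so it sends each hyperbolic half plane $H$ to a half plane $h_*H$.

\begin{thmx}\label{thm:B}
There is a universal constant $\delta$ with the following property. Every $f$ is isotopic to a homeomorphism $\varphi$ for which one can assign to each open half plane $H\subset\Hyp$ an open set $H'$, within Hausdorff distance $\delta$ of $H$, so that:
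\begin{enumerate}
\item $h(H')=(h_*H)'$ for every lift $h$ of every power of $\varphi$;
\item nested half planes give nested sets, and disjoint half planes give disjoint sets;
\item every intersection of sets $H'$ is connected.
\end{enumerate}
\end{thmx}

We call $\varphi$ a \emph{straight} representative. An isometry is straight, and Theorem \ref{thm:B} may be viewed as a substitute for Nielsen realization that holds for every cyclic group of mapping classes. The constant $\delta$ does not depend on the power of $\varphi$, which lets us control all periods at once.

In the other direction, the laminations force periodic points. Let $\K\subset L$ be the set of points where a leaf of $\Lambda^+$ crosses a leaf of $\Lambda^-$. Since $f$ permutes the leaves, it acts on $\K$. Following \cite{CCF,Bu}, we call this action the \emph{core dynamical system}. Throughout, ``period'' means least period.

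\begin{thmx}\label{thm:C}
Let $f$ be any mapping class of $L$ and let $C\subset\K$ be compact. For some $N$, every homeomorphism isotopic to $f$ has at least as many points of period $n$ as the core dynamical system has in $C$, for all $n>N$.
\end{thmx}

This is the analogue for arbitrary mapping classes of Theorem C of \cite{Bu}, which treats atoroidal Handel--Miller maps. As there, $N$ cannot be removed. Under a recurrence hypothesis, however, Thurston's theorem holds with no exceptions. A \emph{saddle} is a lift of a positive power of $f$ whose periodic points on the circle are finite in number, at least four, and alternately attracting and repelling. The geodesics joining consecutive attracting points of a saddle are leaves of $\Lambda^+$, and those joining consecutive repelling points are leaves of $\Lambda^-$. We call them \emph{saddle leaves}. An irreducible pseudo-Anosov class is \emph{perfect} if each leaf of $\Lambda^\pm$ is a limit of saddle leaves of $\Lambda^\pm$ other than itself.

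\begin{thmx}\label{thm:D}
A perfect pseudo-Anosov mapping class has a representative $\psi$ that preserves a pair of transverse singular foliations. For every $n\geq1$, every homeomorphism isotopic to $\psi$ has at least as many points of period $n$ as $\psi$.
\end{thmx}

We do not claim that a general mapping class has a representative attaining the minimum for all periods at once.

The laminations $\Lambda^\pm$ are built from the periodic points of lifts on the circle, as in Nielsen's approach to compact surfaces \cite{HT,CB}. In Lemma \ref{lem:link} we show that the discreteness of the deck group alone prevents their leaves from crossing. The main difficulty is Theorem \ref{thm:B}. A big mapping class need not preserve any hyperbolic structure, or even any quasiconformal class of them. Instead, we use an idea of Brumfiel \cite{Br} to find structures in which any given finite set of geodesics forms the same pattern before and after applying $f$. These structures may diverge. We record each point by the set of half planes containing it, which gives a compact space in which to take a limit. A vector-valued Crofton integral then shows that the limit is still a plane. It plays the role of the barycenter of Douady and Earle \cite{DE}. The index argument behind Theorem \ref{thm:C} is adapted from \cite{HT} and \cite{Bu}.

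\section{Background}

\subsection{Lifts}

Fix a pants decomposition of $L$, and a hyperbolic metric in which the cuffs have length $1$ and the punctures are cusps. This metric is complete and contains no half planes. Write $L=\Hyp/\Gamma$ and $\cHyp=\Hyp\cup S^1$. The limit set of $\Gamma$ is $S^1$, and axes of hyperbolic elements are dense in the space of geodesics. Lifts of homeomorphisms of $L$ extend to $\cHyp$, and two homeomorphisms are isotopic if and only if they have lifts that agree on $S^1$ \cite{CC}. In particular, homeomorphisms inducing the same outer automorphism of $\Gamma$ are isotopic.

Let $G$ be the fundamental group of the mapping torus of $f$. An element $h\in G$ is a lift of $f^n$, together with the integer $n=\deg h$. Thus $\Gamma$ is the kernel of $\deg\colon G\to\Z$. The action of $G$ on $S^1$ depends only on the mapping class. Each $g$ isotopic to $f$ extends this action to $\cHyp$, and we write $h_g$ for the extension of $h$. When we apply $h$ to a geodesic, we mean its action on the endpoints.

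An \emph{interval} is an open arc $I\subset S^1$ with two distinct endpoints. We write $I^*$ for the complementary interval, $H_I$ for the open half plane facing $I$, and $I\Subset J$ if $\overline I\subset J$. Two geodesics \emph{cross} if they meet transversely. For a closed set $Z\subset S^1$, a \emph{gap} is a component of $S^1\setminus Z$, a \emph{chord} is a geodesic with both endpoints in $Z$, and a \emph{side} is a chord joining the endpoints of a gap. The convex hull of $Z$ in $\Hyp$ is $Q(Z)$. Two closed sets are \emph{linked} if a chord of one crosses a chord of the other. We use the same symbol for a lamination on $L$ and for its preimage in $\Hyp$.

\subsection{Circle homeomorphisms}

Let $h$ be an orientation-preserving homeomorphism of $S^1$. A periodic point is \emph{repelling} (or \emph{attracting}) if it is isolated among periodic points and repels (or attracts) on both sides.

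\begin{mydef}
If $h$ has periodic points, $Z^+(h)$ is the set of those that are not repelling. Otherwise $Z^+(h)$ is the unique minimal set of $h$. Put $Z^-(h)=Z^+(h^{-1})$.
\end{mydef}

These sets are closed and nonempty, and do not change when $h$ is replaced by a positive power. Between two repelling points there is a point of $Z^+(h)$. So \emph{each gap of $Z^+(h)$ contains at most one periodic point}, and likewise for $Z^-(h)$. An element of $G$ of positive degree is a saddle exactly when $Z^+(h)$ and $Z^-(h)$ are disjoint and each has at least two points.

\begin{lemma}\label{lem:circle}
Let $I$ be an interval. If $I$ meets $Z^+(h)$, the lengths of $h^{-n}I$ for $n\geq0$ are bounded away from $0$. If $\overline I$ misses $Z^+(h)$, they tend to $0$.
\end{lemma}

\begin{proof}
If $h$ has periodic points, pass to a power fixing them all. If $I$ contains two fixed points, every $h^{-n}I$ contains the arc of $I$ between them. If it contains only one, and that point is not repelling, then every $h^{-n}I$ contains a fixed one-sided neighborhood of it. On a gap of $Z^+(h)$, the maps $h^{-n}$ converge locally uniformly to a constant. This proves both claims.

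Otherwise $h$ is semiconjugate to an irrational rotation. If $I$ meets the minimal set, the images of the $h^{-n}I$ under the semiconjugacy all have the same positive length, and we conclude by uniform continuity. If $\overline I$ misses the minimal set, the $h^{-n}I$ are pairwise disjoint.
\end{proof}

\subsection{Two topological lemmas}

The first lemma is a form of Brumfiel's fixed point theorem \cite{Br}, which gives every mapping class of a closed surface a fixed point in the real spectrum compactification of Teichm\"uller space (see also \cite{BIPP2}). We need it for maps that are only continuous, so we include a proof.

\begin{lemma}\label{lem:brumfiel}
Let $T$ be a contractible semialgebraic set, partitioned into finitely many semialgebraic pieces, and let $F\colon T\to T$ be continuous. Then $m$ and $F(m)$ lie in the same piece for some $m\in T$.
\end{lemma}

\begin{proof}
We may assume $T$ is bounded. Triangulate $\overline T$ so that each piece is a union of open simplices \cite[Theorem 9.2.1]{BCR}. Let $T_0$ be the subcomplex of the barycentric subdivision spanned by the barycenters lying in $T$. Discarding the other barycentric coordinates and renormalizing gives a deformation retraction $r\colon T\to T_0$, which keeps each point in its original open simplex. So $T_0$ is a contractible compact polyhedron, and $r\circ F$ has a fixed point $m\in T_0$ by the Lefschetz theorem. Then $m=r(F(m))$ and $F(m)$ lie in the same open simplex.
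\end{proof}

\begin{lemma}\label{lem:open}
Let $\Gamma'\leq\Gamma$ be nonabelian, and let $U\subset\Hyp$ be nonempty, open, connected, simply connected, and $\Gamma'$-invariant. Then there is a $\Gamma'$-equivariant orientation-preserving homeomorphism $U\to\Hyp$.
\end{lemma}

\begin{proof}
The inclusion $U/\Gamma'\to\Hyp/\Gamma'$ is a homotopy equivalence. If the target is closed, it is onto. Otherwise we use \cite[Theorem 1.1]{DGN}: a homotopy equivalence between noncompact oriented surfaces, other than the plane and the annulus, is homotopic to an orientation-preserving homeomorphism if it preserves the Goldman bracket. An open embedding preserves the bracket.
\end{proof}

\section{The canonical laminations}

The following lemma replaces the compactness arguments of the finite type theory.

\begin{lemma}\label{lem:link}
Let $h,k\in G$ have positive degree. If $Z^+(h)$ and $Z^+(k)$ are linked, then $h$ and $k$ have a common positive power. In particular $Z^+(h)=Z^+(k)$.
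\end{lemma}

\begin{proof}
Passing to powers, assume $\deg h=\deg k$, so that $\gamma_n=h^{-n}k^n$ lies in $\Gamma$. Choose disjoint intervals $I_1,J_1,I_2,J_2$, in this cyclic order, with each $I_i$ meeting $Z^+(h)$ and each $J_i$ meeting $Z^+(k)$. By Lemma \ref{lem:circle}, there are intervals $A_i$ and $B_i$ such that $A_i\subset h^{-n}I_i$ and $B_i\subset k^{-n}J_i$ along a subsequence. Since $\gamma_nB_i\subset h^{-n}J_i$, the intervals $\gamma_nB_1$ and $\gamma_nB_2$ lie in different components of $S^1\setminus(A_1\cup A_2)$. So they stay a definite distance apart.

A sequence of distinct elements of $\Gamma$ has a subsequence converging to a constant on the complement of one point of $S^1$. Hence $\gamma_n=\gamma_m$ for some $n<m$, which says that $h^{m-n}=k^{m-n}$.
\end{proof}

\begin{mydef}
Let $\Lambda^\pm$ be the closure of the set of sides of the sets $Z^\pm(h)$, where $h\in G$ has positive degree. A geodesic is \emph{free} if it crosses no leaf of $\Lambda^+$ or $\Lambda^-$. Let $\rho$ be the set of free geodesics that cross no free geodesic.
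\end{mydef}

Crossing is an open condition. So Lemma \ref{lem:link}, applied to $f$ and to $f^{-1}$, shows that
\begin{equation}\label{eq:chord}
\text{no leaf of $\Lambda^\pm$ crosses a chord of $Z^\pm(h)$, for any $h$ of positive degree.}
\end{equation}
In particular $\Lambda^+$ and $\Lambda^-$ are laminations, and no leaf of $\Lambda^\pm$ meets the interior of $Q(Z^\pm(h))$. The set $\rho$ is also a lamination. All three are $G$-invariant and depend only on the action of $G$ on $S^1$. The definition of $\rho$ is modeled on the canonical reduction system of \cite{HT} and the decomposition of geodesic currents in \cite{BIPP1}.

\begin{lemma}\label{lem:filled}
Let $P$ be a component of $\Hyp\setminus\rho$ that meets $\Lambda^+\cup\Lambda^-$. Then no free geodesic meets $P$. The laminations $\Lambda^\pm$ have no common leaf in $P$, and leaves fixed by elements of positive degree are dense in both $\Lambda^+\cap P$ and $\Lambda^-\cap P$.
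\end{lemma}

\begin{proof}
Let $\ell$ be a leaf meeting $P$. It crosses no free geodesic and is not in $\rho$, so it is not free. Let $\mathcal C$ be the set of leaves joined to $\ell$ by a finite chain of crossing leaves, and let $W\supset\ell$ be the interior of their closed convex hull.

Every geodesic $m$ meeting $W$ crosses a leaf of $\mathcal C$. Otherwise $m\notin\mathcal C$, and $m$ would divide $\mathcal C$ into two nonempty families with no crossings between them. It follows that no free geodesic meets $W$, and that every leaf meeting $W$ belongs to $\mathcal C$. Hence a side of $W$ is crossed by no leaf and by no free geodesic, so it lies in $\rho$. Thus $W=P$.

A common leaf of $\Lambda^+$ and $\Lambda^-$ is free, so there is none in $P$. If $h$ has no periodic points on $S^1$, the sides of $Z^+(h)=Z^-(h)$ are common leaves. So any side of $Z^\pm(h)$ that meets $P$ is fixed by a power of $h$. Such sides are dense by definition.
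\end{proof}

\begin{lemma}\label{lem:sides}
Suppose $h$ has positive degree and fixes the endpoints of crossing leaves $\ell^+$ of $\Lambda^+$ and $\ell^-$ of $\Lambda^-$. Then $\ell^\pm$ is a side of $Z^\pm(h)$.
\end{lemma}

\begin{proof}
By \eqref{eq:chord}, one of the two intervals bounded by $\ell^+$ misses $Z^+(h)$. It contains an endpoint of $\ell^-$, which is fixed. The gap of $Z^+(h)$ containing this interval has no other fixed point, so both endpoints of $\ell^+$ lie in $Z^+(h)$. The argument for $\ell^-$ is the same.
\end{proof}

\section{The proof of Theorem B}

\subsection{Positions}

We first describe points of $\cHyp$ in a way that makes sense after applying any homeomorphism of the circle. Recording a point by the half planes containing it is familiar from Sageev's construction of cube complexes \cite{Sa}. Let $\I$ be the space of intervals, topologized by their endpoints.

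\begin{mydef}
A \emph{position} is a subset $\sigma\subset\I$ such that:
\begin{enumerate}
\item[(P1)] $J\in\sigma$ if and only if $I\in\sigma$ for some $I\Subset J$;
\item[(P2)] $I$ and $I^*$ are never both in $\sigma$;
\item[(P3)] if $I\Subset J$, then $I^*\in\sigma$ or $J\in\sigma$.
\end{enumerate}
The space $\U$ of positions has the topology generated by the sets $\{\sigma: I\in\sigma\}$.
\end{mydef}

A position is open in $\I$ and closed under enlarging intervals, and any two of its members intersect. If $J\in\sigma\setminus\tau$, then (P1) and (P3) give an $I\Subset J$ with $I\in\sigma$ and $I^*\in\tau$. So distinct positions are never nested, and $\U$ is Hausdorff. The group $\mathrm{Homeo}^+(S^1)$ acts on $\U$ by homeomorphisms. Setting
\[\sigma_x=\{I: x\in H_I\cup I\}\]
gives a continuous map $x\mapsto\sigma_x$ from $\cHyp$ to $\U$.

\begin{lemma}
The space $\U$ is compact and metrizable.
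\end{lemma}

\begin{proof}
Let $\J\subset\I$ be countable, dense, and closed under $*$. By (P1), its members generate the topology, so it suffices to prove sequential compactness. Given positions $\sigma_j$, pass to a subsequence along which the membership of each element of $\J$ stabilizes. Let $\sigma$ be the set of $J$ such that some $I\Subset J$ lies in $\sigma_j$ for all large $j$. Then (P1) and (P2) hold. For (P3), choose $I\Subset I_1\Subset I_2\Subset J$ with $I_1,I_2\in\J$, and apply (P3) for $\sigma_j$ to $I_1\Subset I_2$. Finally $\sigma_j\to\sigma$.
\end{proof}

Call $\sigma$ \emph{interior} if it is not $\sigma_z$ for any $z\in S^1$. Then each $z$ lies in an interval $I$ with $I^*\in\sigma$, since otherwise (P3) gives $\sigma_z\subset\sigma$. Finitely many such intervals cover $S^1$. We conclude that
\begin{equation}\label{eq:short}
\text{if $\sigma$ is interior, then $I^*\in\sigma$ and $I\notin\sigma$ for all sufficiently short $I$,}
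\end{equation}
and that this holds uniformly on a neighborhood of $\sigma$.

\subsection{A barycenter}

\begin{prop}\label{prop:bary}
There are a constant $\delta_0$ and a continuous $\mathrm{PSL}_2(\mathbb R)$-equivariant map $\beta\colon\U\to\cHyp$ with the following properties.
\begin{enumerate}
\item For $z\in S^1$ we have $\beta(\sigma_z)=z$. If $\sigma$ is interior, then $\beta(\sigma)\in\Hyp$, and $d(\beta(\sigma),H_I)\leq\delta_0$ for all $I\in\sigma$.
\item Let $\sigma\neq\tau$ be interior. Suppose there are $a,b\in S^1$ such that $a\in I$ and $b\in I^*$ whenever $I\in\sigma$ and $I^*\in\tau$. Then $\beta(\sigma)\neq\beta(\tau)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the hyperboloid model $\Hyp\subset\mathbb R^{2,1}$. Let $n_I$ be the unit spacelike vector with $H_I=\{p:\langle p,n_I\rangle>0\}$, so that $n_{I^*}=-n_I$. Let $dI$ be the Liouville measure on $\I$, which is smooth and invariant under isometries and under $*$.

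For any position $\sigma$, almost every $I$ has exactly one of $I,I^*$ in $\sigma$. Indeed, by (P3) the exceptional set contains no pair $I\Subset J$. So it meets each family of concentric intervals at most once, and it is null by Fubini's theorem. For interior $\sigma$ and $\tau$, the set $\sigma\setminus\tau$ is relatively compact in $\I$ by \eqref{eq:short}. Define
\[V(\sigma,\tau)=\int_{\sigma\setminus\tau}n_I\,dI=\frac12\int_{\I}(\mathbf 1_\sigma-\mathbf 1_\tau)\,n_I\,dI.\]
Then $V(\sigma,\tau)+V(\tau,\kappa)=V(\sigma,\kappa)$.

Let $p\neq q$ be points of $\Hyp$. The vector $V(\sigma_q,\sigma_p)$ is fixed by the reflection in the line $pq$, and negated by the half turn exchanging $p$ and $q$. So it equals $c(p,q)(q-p)$. Here $c(p,q)>0$, because $q-p$ is spacelike and $\langle n_I,q-p\rangle>0$ on $\sigma_q\setminus\sigma_p$. Three noncollinear points of $\Hyp$ are linearly independent, so additivity forces $c$ to be constant. Scale $dI$ so that $c=1$. Then
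\[B(\sigma)=p+V(\sigma,\sigma_p)\]
is independent of $p\in\Hyp$, and $B(\sigma)-B(\tau)=V(\sigma,\tau)$. The map $B$ is equivariant, and it is continuous on interior positions by dominated convergence. Since $\langle n_I,p\rangle\leq0$ for $I\notin\sigma_p$, we have $\langle B(\sigma),p\rangle\leq-1$ for every $p\in\Hyp$. So $B(\sigma)$ is future timelike, of length $|B(\sigma)|\geq1$. Put $\beta(\sigma)=B(\sigma)/|B(\sigma)|$, and put $\beta(\sigma_z)=z$ for $z\in S^1$.

To prove (1), let $r(p)=\sup_{I\in\sigma}d(p,H_I)$. By \eqref{eq:short} this continuous function is finite and tends to infinity at $S^1$, so it has a minimum $R=r(p)$. Suppose $R$ is large. The intervals $I\in\sigma$ with $d(p,H_I)>R-2$ have small visual angle from $p$ and pairwise intersect, so they lie in nearly the same direction. Moving $p$ a unit distance in that direction would decrease $r$ by at least $1/2$. Hence $R$ is bounded by a universal constant. The geodesics bounding members of $\sigma\setminus\sigma_p$ pass within $R$ of $p$, so $-\langle B(\sigma),p\rangle$ is universally bounded. As $|B(\sigma)|\geq1$, so is $d(\beta(\sigma),p)$. This proves (1), and continuity at $\sigma_z$ follows from (1).

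To prove (2), represent $a$ and $b$ by future null vectors. The set of $I\in\sigma$ with $I^*\in\tau$ is open and nonempty, and has full measure in $\sigma\setminus\tau$. On this set $\langle n_I,a\rangle>0>\langle n_I,b\rangle$. So $B(\sigma)-B(\tau)$ pairs with two future null vectors with opposite signs, and is therefore spacelike. Hence the timelike vectors $B(\sigma)$ and $B(\tau)$ are not proportional.
\end{proof}

For $u\in\mathrm{Homeo}^+(S^1)$, let $Y_u=\{u^{-1}\sigma_x:x\in\cHyp\}$, a compact subset of $\U$. The next lemma says that these disks cannot degenerate.

\begin{lemma}\label{lem:limit}
Let $Y$ be a Hausdorff limit of sets $Y_{u_j}$. Then $\beta\colon Y\to\cHyp$ is a homeomorphism. Any two interior positions $\sigma,\tau\in Y$ lie in a continuum in $Y$ whose points are interior positions containing $\sigma\cap\tau$.
\end{lemma}

\begin{proof}
The map $x\mapsto\beta(u_j^{-1}\sigma_x)$ is a continuous self-map of $\cHyp$ restricting to a homeomorphism of $S^1$, so it is onto. By compactness, $\beta(Y)=\cHyp$.

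Let $\sigma\neq\tau$ be interior positions in $Y$, written as limits of $u_j^{-1}\sigma_{x_j}$ and $u_j^{-1}\sigma_{y_j}$. For large $j$, the points $x_j$ and $y_j$ are distinct and lie in $\Hyp$. Let $u_j(a_j)$ and $u_j(b_j)$ be the endpoints of the geodesic through them, beyond $x_j$ and beyond $y_j$ respectively. Pass to a subsequence so that $a_j\to a$ and $b_j\to b$.

Suppose $I\in\sigma$ and $I^*\in\tau$. Choose $I_1\Subset I$ in $\sigma$ and $I_2\Subset I^*$ in $\tau$. For large $j$, the points $x_j$ and $y_j$ lie in the disjoint half planes $H_{u_jI_1}$ and $H_{u_jI_2}$. So $a_j\in I_1$ and $b_j\in I_2$, whence $a\in I$ and $b\in I^*$. By Proposition \ref{prop:bary}, $\beta$ is injective on $Y$. As $Y$ is compact, it is a homeomorphism.

Finally, the images in $Y_{u_j}$ of the segments $[x_j,y_j]$ subconverge to a continuum in $Y$ containing $\sigma$ and $\tau$. Let $\kappa$ be a point of it, let $J\in\sigma\cap\tau$, and choose $I\Subset J$ in $\sigma\cap\tau$. For large $j$ the whole segment lies in $H_{u_jI}$. So $I^*\notin\kappa$, and $J\in\kappa$ by (P3). By \eqref{eq:short}, $\kappa$ contains the complements of all short intervals, so it is interior.
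\end{proof}

\subsection{An invariant plane}

\begin{prop}\label{prop:invariant}
Some Hausdorff limit $Y$ of sets $Y_{u_j}$ is $G$-invariant.
\end{prop}

\begin{proof}
Fix $h\in G$ of degree $1$. Let $\J$ be a finite set of intervals whose endpoints are attracting fixed points of hyperbolic elements of $\Gamma$. The \emph{$\J$-type} of a set $A\subset\U$ is the finite set $\{\sigma\cap\J:\sigma\in A\}$. We first find $u$ such that $Y_u$ is $\Gamma$-invariant and has the same $\J$-type as $hY_u$.

Choose a connected union $K\subset L$ of finitely many pants such that $\pi_1K\leq\Gamma$ contains the elements defining $\J$. Let $T$ be the set of hyperbolic structures on $L$ obtained by varying the lengths of the cuffs of $K$ and the twists along its interior cuffs. Each $m\in T$ is bi-Lipschitz to the original metric. So its holonomy is conjugate to $\Gamma$ by a circle homeomorphism $u_m$, and $Y_{u_m}$ is $\Gamma$-invariant.

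Use the exponentials of the lengths and twists as coordinates on $T$. Then $T$ is a product of open rays, and the holonomy matrices of elements of $\pi_1K$ are semialgebraic functions on $T$. The $\J$-type of $Y_{u_m}$ records which patterns of finitely many half planes, bounded by fixed points of these matrices, are realized by a point of $\cHyp$. By the Tarski--Seidenberg theorem, $\J$-types partition $T$ into finitely many semialgebraic pieces.

Let $F(m)\in T$ be the structure with the same Fenchel--Nielsen coordinates on $K$ as $f_*m$. The map $F$ is continuous. The holonomies of $F(m)$ and $f_*m$ are conjugate on $\pi_1K$, and the circle homeomorphism belonging to $f_*m$ is $u_mh^{-1}$. So $Y_{u_{F(m)}}$ has the same $\J$-type as $Y_{u_mh^{-1}}=hY_{u_m}$. Lemma \ref{lem:brumfiel} now provides the required $u=u_m$.

Apply this to finite sets $\J_1\subset\J_2\subset\cdots$ with dense union, obtaining homeomorphisms $u_j$. Pass to a subsequence so that $Y_{u_j}\to Y$. Then $Y$ is $\Gamma$-invariant and $hY_{u_j}\to hY$. If $\sigma_j\to\sigma$ and $\tau_j\cap\J_j=\sigma_j\cap\J_j$, then $\tau_j\to\sigma$ by (P1). So $Y_{u_j}$ and $hY_{u_j}$ have the same limit, and $hY=Y$.
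\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Use $\beta\colon Y\to\cHyp$ to transport the action of $G$ on $Y$ to $\cHyp$. This extends the given action on $S^1$. Since $\beta$ is equivariant, $\Gamma$ acts by the original deck transformations. So the elements of degree $1$ descend to a homeomorphism $\varphi$ of $L$ isotopic to $f$. For $H=H_I$, define
\[H'=H'_I=\{\beta(\sigma):\sigma\in Y\text{ is interior and }I\in\sigma\}.\]
These sets are open and satisfy (1) and (2), and (3) holds by Lemma \ref{lem:limit}.

By Proposition \ref{prop:bary}, $H'_I$ lies within $\delta_0$ of $H_I$. If $I\notin\sigma$, then $\sigma$ contains every $J\Supset I^*$, so $\beta(\sigma)$ lies within $\delta_0$ of $H_{I^*}$. Hence $H'_I$ contains every point farther than $\delta_0$ from $H_{I^*}$. We may take $\delta=\delta_0+1$.
\end{proof}

\begin{corollary}\label{cor:fixed}
Suppose $h\in G$ has positive degree and $h_\varphi$ fixes $x\in\Hyp$. Then every interval $I$ with $x\in H'_I$ meets both $Z^+(h)$ and $Z^-(h)$. In particular, each of these sets has at least two points.
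\end{corollary}

\begin{proof}
Write $x=\beta(\sigma)$ with $\sigma\in Y$, so that $h\sigma=\sigma$. Suppose $I\in\sigma$ misses $Z^+(h)$, and choose $J\Subset I$ in $\sigma$. The intervals $h^{-n}J$ lie in $\sigma$ and shrink by Lemma \ref{lem:circle}, contradicting \eqref{eq:short}. The same argument applies to $Z^-(h)$. By \eqref{eq:short}, no point of $S^1$ lies in every member of $\sigma$, which gives the last claim.
\end{proof}

\section{The proof of Theorem A}

The mapping class $f$ has a representative preserving $\rho$, by the straightening proposition for laminations in \cite[Section 2]{BFT}. So the first return maps are defined. Let $P\subset\Hyp$ be a component of the preimage of $X$, with stabilizers $G_P\leq G$ and $\Gamma_P\leq\Gamma$. Then $X=P/\Gamma_P$, and $f_X$ corresponds to the positive generator of $G_P/\Gamma_P\cong\Z$. The set $E\subset S^1$ of ideal points of $P$ has at least three elements, and $P$ is the interior of $Q(E)$.

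\begin{proof}[Proof of Theorem \ref{thm:A}]
If $P$ meets $\Lambda^+\cup\Lambda^-$, then $f_X$ is pseudo-Anosov by Lemma \ref{lem:filled}. Assume from now on that it does not.

\emph{Case 1: $E\subset Z^+(h)\cap Z^-(h)$ for some $h$ of positive degree.} If $h$ has periodic points, a power $k$ of $h$ fixes $E$ pointwise, and so lies in $G_P$. For $\gamma\in\Gamma_P$, the commutator $[k,\gamma]\in\Gamma$ fixes at least three points of $S^1$, so it is trivial. Thus a power of $f_X$ acts trivially on $\pi_1X$, and $f_X$ has finite order.

Otherwise $Z=Z^\pm(h)$ is the minimal set of $h$. Its chords are free by \eqref{eq:chord}, so no leaf of $\rho$ meets the interior of $Q(Z)$. Hence $E=Z$. For $\gamma\in\Gamma_P$, the sets $Z^+(h)$ and $Z^+(\gamma h\gamma^{-1})$ are equal and infinite, hence linked. By Lemma \ref{lem:link}, $\gamma$ commutes with a power of $h$. That power has no finite invariant set in $S^1$, so $\gamma=1$. Thus $X$ is a disk and $Z\neq S^1$ is a Cantor set, and $f_X$ is an irrational rotation.

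\emph{Case 2: there is no such $h$.} Let $h\in G_P$ have positive degree. One of $Z^\pm(h)$, say $Z$, does not contain $E$. If $Z$ has at least two points, then $P$ misses the sides of $Z$ and is not contained in $Q(Z)$, so it is disjoint from $Q(Z)$. Therefore
\begin{equation}\label{eq:gap}
\text{$Z$ is a single point, or $Z$ lies in the closure of a unique gap of $E$.}
\end{equation}
In either case $h$ has a fixed point on $S^1$.

If $X$ is a disk, $f_X$ is isotopic to a translation of the plane. If $X$ is an annulus, then $f_X$ preserves its ends. For otherwise a lift would conjugate the generator of $\Gamma_P$ to its inverse, so it would exchange the endpoints of an axis and have no fixed point on $S^1$. Hence $f_X$ is isotopic to an irrational rotation of the annulus. Neither map has periodic points.

Now suppose $\Gamma_P$ is nonabelian. With $\varphi$ as in Theorem \ref{thm:B}, let
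\[P'=\bigcap_{I\text{ a gap of }E}H'_{I^*}.\]
This set is $G_P$-invariant and connected. It is open, by \eqref{eq:short} and because only finitely many gaps exceed any given length. By (P1)--(P3), the complement of $H'_{I^*}$ in $\Hyp$ is $\bigcap_{J\Supset I}H'_J$, which is connected and unbounded. So the complement of $P'$ has no bounded component, and $P'$ is simply connected.

To see that $P'$ is nonempty, note that $E$ contains the uncountable limit set of $\Gamma_P$. So it contains two points that lie in the closure of no gap. Let $J$ be an interval bounded by them. As $\Hyp$ is connected, some interior $\sigma\in Y$ contains neither $J$ nor $J^*$. Each gap $I$ satisfies $I\Subset J$ or $I\Subset J^*$, so $I^*\in\sigma$ by (P3). Thus $\beta(\sigma)\in P'$.

By \eqref{eq:gap} and Corollary \ref{cor:fixed}, no $h\in G_P$ of positive degree has a fixed point in $P'$. So the homeomorphism of $P'/\Gamma_P$ induced by the generator of $G_P/\Gamma_P$ has no periodic points. By Lemma \ref{lem:open}, $P'$ and $P$ are $\Gamma_P$-equivariantly homeomorphic. We obtain a homeomorphism of $X$ with no periodic points that induces the same outer automorphism as $f_X$, and is therefore isotopic to it.
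\end{proof}

Note that the single homeomorphism $\varphi$ of $L$ serves for all the nonabelian Brouwer pieces at once.

\section{The proof of Theorem C}

A point $z\in S^1$ is \emph{recurrent} if a geodesic ray to $z$ projects to a ray that returns to some compact subset of $L$ at arbitrarily late times. A saddle is \emph{recurrent} if all its periodic points on $S^1$ are.

A nontrivial element of $\Gamma$ has at most two periodic points on $S^1$. So for a saddle $h$, the stabilizer in $G$ of the pair $(Z^+(h),Z^-(h))$ meets $\Gamma$ trivially and is infinite cyclic. We call $h$ \emph{primitive} if it generates this stabilizer.

\subsection{Recurrent saddles}

The argument in the next proposition follows \cite[Lemma 3.1]{HT} and \cite[Lemmas 3.3 and 3.4]{Bu}.

\begin{prop}\label{prop:persist}
Let $g$ be isotopic to $f$, and let $h$ be a primitive recurrent saddle of degree $n$. Then $h_g$ has a fixed point in $\Hyp$, and this projects to a point of period $n$ of $g$. Primitive saddles that are not conjugate under $\Gamma$ give different points of $L$.
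\end{prop}

\begin{proof}
If $h$ has no fixed point on $S^1$, Brouwer's theorem gives one in $\Hyp$. Otherwise $h$ has $2k\geq4$ fixed points on $S^1$, alternately attracting and repelling.

The conjugates $\gamma^{-1}h\gamma$ with $\gamma\in\Gamma$ are distinct elements of the coset $h\Gamma$, since an element commuting with $h$ preserves $Z^\pm(h)$. Given a compact set $A\subset\Hyp$ and $R>0$, only finitely many elements of this coset move some point of $A$ by at most $R$. Hence the points of $\Gamma A$ that $h_g$ moves by at most $R$ form a bounded set.

Let $z$ be a fixed point of $h$ on $S^1$. By recurrence, there are tangent vectors to a ray to $z$, tending to $z$, whose $\Gamma$-translates converge. Choose an axis $\alpha$ of an element of $\Gamma$ that crosses the geodesic tangent to the limit vector. Then translates of $\alpha$ cut off arbitrarily small intervals around $z$. Because $\alpha$ projects to a closed curve, there is an $R$ such that for every $\gamma\in\Gamma$, the line $h_g(\gamma\alpha)$ lies within $R$ of the geodesic $h\gamma\alpha$. By the previous paragraph, we may choose a translate $\alpha_z$, as close to $z$ as we like, every point of which is moved more than $R$ by $h_g$.

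Work in the Klein model, and let $D$ be the convex region left after cutting off the $2k$ small half planes bounded by the $\alpha_z$. For $x\in\alpha_z$, slide $h_g(x)$ along a geodesic to its nearest point on the geodesic $h\alpha_z$. This homotopy creates no fixed points on $\partial D$. Let $v(x)$ be the Euclidean vector from $x\in\partial D$ to its resulting image.

The field $v$ points strictly outward along $\alpha_z$ when $z$ is attracting, and strictly inward along all other arcs of $\partial D$. At the two ends of an attracting $\alpha_z$, it points to a point of the interval that was cut off. So, relative to the counterclockwise tangent of $\partial D$, the field makes one full clockwise turn for each attracting point and no other net turn. Its winding number is $1-k\neq0$. Therefore $h_g$ has a fixed point $q$ in the interior of $D$.

The stabilizer of $q$ in $G$ meets $\Gamma$ trivially, so it is cyclic. Its positive generator is a root of $h$, so it preserves $Z^\pm(h)$, and it equals $h$ by primitivity. Thus the image of $q$ in $L$ has period $n$, and it determines $h$ up to conjugacy under $\Gamma$.
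\end{proof}

The next lemma produces recurrence from crossings.

\begin{lemma}\label{lem:rec}
Let $h$ and $k$ be saddles, and let $\ell$ be a side of $Z^+(h)$ with endpoint $z$. Let $J$ be the gap of $Z^-(h)$ containing $z$. Suppose a side $\ell'$ of $Z^-(k)$ crosses $\ell$, has both endpoints in $\overline J$, and is not the geodesic bounding $J$. Then $z$ is recurrent. The same holds with the signs exchanged.
\end{lemma}

\begin{proof}
Pass to powers so that $h$ and $k$ have the same degree and fix their periodic points. The interval $J$ is the basin of $z$. So one endpoint of $h^n\ell'$ tends to $z$, while the other tends to $z$ or is an endpoint of $J$. Hence the points $w_n=\ell\cap h^n\ell'$ tend to $z$ along $\ell$.

The element $k^nh^{-n}$ lies in $\Gamma$, and it carries $w_n$ to $k^n\ell\cap\ell'$. The endpoints of $\ell'$ are repelling for $k$, so $k^n\ell$ converges to a geodesic that still crosses $\ell'$. Thus the $w_n$ project into a compact subset of $L$. For the last claim, replace $f$ by $f^{-1}$.
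\end{proof}

\subsection{Periodic points of the core}

Call a point of $\K$ \emph{good} if it lifts to the intersection of $Q(Z^+(h))$ and $Q(Z^-(h))$, where $h$ is a recurrent saddle with exactly four periodic points. Taking $h$ primitive, the period of the point is $\deg h$, and distinct good points give nonconjugate saddles. By Proposition \ref{prop:persist}, every $g$ isotopic to $f$ has at least as many points of period $n$ as there are good points of period $n$. So Theorem \ref{thm:C} follows from the next statement.

\begin{theorem}
A compact set $C\subset\K$ contains only finitely many periodic points of the core dynamical system that are not good.
\end{theorem}

\begin{proof}
We first show that a leaf in $\Hyp$ contains at most two lifts of periodic points. Consider two such points on a leaf $\ell^+$ of $\Lambda^+$. Choose $h$ and $k$ of the same positive degree that fix the endpoints of both leaves through the first and the second point, respectively. Then $\gamma=h^{-1}k\in\Gamma$ fixes the endpoints of $\ell^+$.

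Suppose $\gamma\neq1$. Then $\ell^+$ is its axis and $h$ commutes with $\gamma$. The closed set $Z^-(h)$ is then $\gamma$-invariant, so it contains both endpoints of $\ell^+$. But a leaf of $\Lambda^-$ crosses $\ell^+$, contradicting \eqref{eq:chord}. So $h=k$. By Lemma \ref{lem:sides}, each periodic point on $\ell^+$ therefore lies on a side of $Z^-(h)$. This side ends at the unique periodic point in the gap of $Z^+(h)$ bounded by $\ell^+$, so there are at most two possibilities. Leaves of $\Lambda^-$ are treated in the same way.

Now suppose $C$ contains infinitely many periodic points that are not good. Lift them to a sequence $\ell_j^+\cap\ell_j^-$ converging to a point where two leaves cross. After passing to a subsequence, the leaves are all distinct, every $\ell_i^+$ crosses every $\ell_j^-$, and $\ell_j^\pm$ separates $\ell_{j-1}^\pm$ from $\ell_{j+1}^\pm$. By Lemma \ref{lem:sides}, $\ell_j^\pm$ is a side of $Z^\pm(h_j)$ for some $h_j$ of positive degree.

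Fix $j\geq2$ and write $Z^\pm=Z^\pm(h_j)$. Suppose $Z^+$ has at least three points. The leaves $\ell^+_{j-1}$ and $\ell^+_{j+1}$ miss the interior of $Q(Z^+)$. So $\ell_j^-$ crosses a second side $s^+$ of $Z^+$, which lies between these two leaves or equals one of them. A side of $Z^-$ that crosses both $\ell_j^+$ and $s^+$ joins the unique periodic points of the two corresponding gaps. So $\ell_j^-$ is the only such side, and its endpoints are repelling.

If $Z^-$ also had at least three points, the same reasoning would give a second side of $Z^-$ between $\ell^-_{j-1}$ and $\ell^-_{j+1}$. It would cross $\ell^+_{j-1}$ and $\ell^+_{j+1}$, hence both $\ell_j^+$ and $s^+$, which is impossible. So $Z^-$ consists of two repelling points. Each of its two gaps contains at most one periodic point, contradicting $|Z^+|\geq3$.

Thus $|Z^+|=2$, and by symmetry $|Z^-|=2$. So for $j\geq2$, the element $h_j$ is a saddle with exactly four periodic points. Now apply Lemma \ref{lem:rec} to $h_3$, using the four leaves $\ell_2^\pm$ and $\ell_4^\pm$. It shows that $h_3$ is recurrent, so $\ell_3^+\cap\ell_3^-$ projects to a good point. This is a contradiction.
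\end{proof}

\section{The pseudo-Anosov case}

Throughout this section $f$ is a perfect pseudo-Anosov class. Thus $\Lambda^\pm$ has no isolated leaves, and by Lemma \ref{lem:filled} no geodesic is free. We collapse the laminations to foliations as in \cite[Chapter 6]{CB}. The new feature is that some of the sets to be collapsed are noncompact, and these must be deleted.

A \emph{plaque} of $\Lambda^\pm$ is either the closure of a complementary region in $\Hyp$, or a leaf that bounds no such region. The plaques of each lamination partition $\Hyp$, and each is the convex hull of its set of ideal vertices. A \emph{cell} is a nonempty intersection of a plaque of $\Lambda^+$ with a plaque of $\Lambda^-$. Two points lie in the same cell exactly when no leaf has them on opposite open sides. Let $U$ be the union of the compact cells, and let $\widehat U$ be the quotient of $U$ in which each cell is collapsed to a point.

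\begin{lemma}\label{lem:collapse}
The action of $G$ on plaques induces an action on $\widehat U$ by homeomorphisms, and $\widehat U$ is $\Gamma$-equivariantly homeomorphic to $\Hyp$.
\end{lemma}

\begin{proof}
A geodesic contained in a cell would be free, so each cell has at most one ideal point. Strict separation by a leaf is an open condition. So a Hausdorff limit in $\cHyp$ of closures of cells is a convex set that is a single ideal point or lies in the closure of one cell.

For $z\in S^1$, let $D_z$ be the union of $z$ with all cells having $z$ as an ideal point. By the previous paragraph, the sets $D_z$ and the compact cells form an upper semicontinuous decomposition of $\cHyp$. In the Klein model its elements are star-shaped continua. Embed $\cHyp$ in the sphere and extend the decomposition by points. By Moore's theorem the quotient is a sphere, in which $S^1$ maps to a Jordan curve. One complementary disk is the image of the exterior of $\cHyp$, so the other is $\widehat U$. As cells are connected, $U$ is open and connected. Its complement in $\Hyp$ has no bounded component, so it is simply connected.

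By Lemma \ref{lem:open}, $U$ is $\Gamma$-equivariantly homeomorphic to $\Hyp$. A compact cell has trivial stabilizer in $\Gamma$, so the cells project to an upper semicontinuous cellular decomposition of the surface $U/\Gamma$. The quotient map of such a decomposition is approximable by homeomorphisms \cite[Section 25]{Da}, hence homotopic to one. This gives the equivariant homeomorphism.

Plaques with vertex sets $Z^+$ and $Z^-$ meet in a compact cell if and only if $Z^+$ and $Z^-$ are disjoint and linked. By the first paragraph, compact cells $(Z^+_j,Z^-_j)$ converge in $\widehat U$ to $(Z^+,Z^-)$ if and only if $\limsup Z_j^\pm\subset Z^\pm$. Both conditions are preserved by $G$, so $G$ acts by homeomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
By Lemma \ref{lem:collapse}, the elements of degree $1$ descend to a homeomorphism $\psi$ of $\widehat U/\Gamma\cong L$ isotopic to $f$. It preserves the two families of images of plaques. We check that these define transverse singular foliations.

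Consider a compact cell with vertex sets $Z^+$ and $Z^-$. These disjoint closed sets alternate around $S^1$ in finitely many blocks, say $k\geq2$ of each. For $1\leq i\leq k$, let $s_i^\pm$ be the side of $Z^\pm$ whose gap contains the $i$th block of $Z^\mp$. Cyclically consecutive sides of opposite signs cross. Each $s_i^\pm$ is a limit of leaves from the side of its gap. Choose a nearby leaf $t_i^\pm$ on that side which is itself a plaque.

The $t_i^\pm$ bound a compact polygon around the cell, and this polygon is a union of cells. At each of its $2k$ corners is a quadrilateral bounded by $s_i^+,t_i^+,s_j^-,t_j^-$. In it, each plaque of $\Lambda^+$ meets each plaque of $\Lambda^-$. Since no leaf is isolated, the plaques meeting a transversal form an interval. So the quadrilateral collapses to a rectangle with its two product foliations. The $2k$ rectangles fit together to form a standard $k$-pronged chart, which is nonsingular if $k=2$.

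Now suppose $h$ has positive degree and fixes this cell. A power of $h$ fixes the endpoints of every $s_i^\pm$, so these are sides of $Z^\pm(h)$ by Lemma \ref{lem:sides}. If $|Z^+(h)|\geq3$, then $Q(Z^+(h))$ is the plaque containing $s_1^+$. If $|Z^+(h)|=2$, then all the $s_i^+$ coincide, and the plaque is this leaf. In both cases $Z^+(h)=Z^+$, and likewise $Z^-(h)=Z^-$. So $h$ is a saddle, and it determines the cell. Thus distinct points of period $n$ of $\psi$ give nonconjugate primitive saddles of degree $n$.

Finally, since $f$ is perfect, each $s_i^\pm$ is a limit of other saddle leaves from the side of its gap. By Lemma \ref{lem:rec}, all these saddles $h$ are recurrent. Proposition \ref{prop:persist} now injects the points of period $n$ of $\psi$ into those of any isotopic homeomorphism.
\end{proof}

\section{Sharpness of results}

\subsection{All four types occur}

Finite order pieces occur already for compactly supported mapping classes, such as Dehn twists. If $f$ generates a free and properly discontinuous infinite cyclic group of isometries of a metric without half planes, then every element of nonzero degree is hyperbolic or parabolic. All three laminations are then empty, and $f$ is of Brouwer type.

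For an irrational rotation, take the example from the introduction of \cite{BFT}. Extend a Denjoy homeomorphism of the equator to the sphere, fixing the poles, and delete its minimal Cantor set. A lift $h$ fixing a lift of the north pole permutes the lifts of the equatorial gaps that border its hemisphere, in the same cyclic order as the Denjoy map. So $h$ has irrational rotation number on $S^1$. The sides of $Z^+(h)=Z^-(h)$ lie in $\rho$ and bound a piece of type (2).

For a perfect pseudo-Anosov class in infinite type, let $A$ be a pseudo-Anosov map of a closed surface $\Sigma$ whose mapping torus has first Betti number at least $2$. Let $\Pi$ be the fundamental group of the mapping torus, and let $h\in\Pi$ be a saddle. Choose a homomorphism $\xi\colon\Pi\to\Z$ that vanishes on $h$ but not on $\pi_1\Sigma$. Put $G=\ker\xi$ and $\Gamma=G\cap\pi_1\Sigma$. Then $L=\Hyp/\Gamma$ has infinite genus, and a generator of $G/\Gamma$ gives a homeomorphism $f$ of $L$.

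The laminations $\Lambda^\pm$ of $A$ are its classical invariant laminations \cite[Chapter 5]{CB}. They have no isolated leaves, and every leaf has dense $\pi_1\Sigma$-orbit. Since $G$ contains all $\Pi$-conjugates of $h$, the laminations of $f$ are the full preimages of those of $A$. So $f$ is a perfect pseudo-Anosov class.

\subsection{The constant in Theorem C}

Section 5 of \cite{Bu} constructs an endperiodic mapping class that has a saddle of degree $1$ with exactly four fixed points on $S^1$, and also has a representative with no fixed points. The two leaves of this saddle cross at a fixed point of the core dynamical system. So $N$ cannot be removed from Theorem \ref{thm:C}, and recurrence cannot be removed from Proposition \ref{prop:persist}.

\begin{thebibliography}{BIPP23}

\bibitem[AP26]{AP} C. Abbott and P. Pham, \emph{Limiting laminations and boundary weights for infinite-type mapping classes}, arXiv:2609.25435.

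\bibitem[BFT23]{BFT} M. Bestvina, F. Fanoni, and J. Tao, \emph{Towards Nielsen--Thurston classification for surfaces of infinite type: well-tempered homeomorphisms}, arXiv:2303.12413.

\bibitem[BCR98]{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[Bru92]{Br} G. Brumfiel, \emph{A Hopf fixed point theorem for semi-algebraic maps}, Real algebraic geometry (Rennes, 1991), Lecture Notes in Math. 1524, Springer, 1992.

\bibitem[Buc24]{Bu} E. Buckminster, \emph{Periodic points of endperiodic maps}, arXiv:2409.05963.

\bibitem[BIPP21]{BIPP1} M. Burger, A. Iozzi, A. Parreau, and M. B. Pozzetti, \emph{Currents, systoles, and compactifications of character varieties}, Proc. Lond. Math. Soc. 123 (2021).

\bibitem[BIPP23]{BIPP2} M. Burger, A. Iozzi, A. Parreau, and M. B. Pozzetti, \emph{The real spectrum compactification of character varieties}, arXiv:2311.01892.

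\bibitem[CC15]{CC} J. Cantwell and L. Conlon, \emph{Hyperbolic geometry and homotopic homeomorphisms of surfaces}, Geom. Dedicata 177 (2015).

\bibitem[CCF21]{CCF} J. Cantwell, L. Conlon, and S. Fenley, \emph{Endperiodic automorphisms of surfaces and foliations}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem[CB88]{CB} A. Casson and S. Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge University Press, 1988.

\bibitem[DGN23]{DGN} S. Das, S. Gadgil, and A. K. Nair, \emph{The Goldman bracket characterizes homeomorphisms between non-compact surfaces}, arXiv:2307.02769.

\bibitem[Dav86]{Da} R. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem[DE86]{DE} A. Douady and C. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem[HT85]{HT} M. Handel and W. Thurston, \emph{New proofs of some results of Nielsen}, Adv. Math. 56 (1985).

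\bibitem[LMT23]{LMT} M. Landry, Y. Minsky, and S. Taylor, \emph{Endperiodic maps via pseudo-Anosov flows}, arXiv:2304.10620.

\bibitem[Sag95]{Sa} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

\bibitem[Thu88]{Th} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).

\end{thebibliography}

\end{document}
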